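\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{question}[theo]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}\newcommand{\bH}{\mathbb H}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}

\title{Non-transitive Anosov flows in higher dimensions:\\ obstructions and examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two constructions of non-transitive Anosov flows in dimension greater than three have been published, one by Franks and Williams and one by Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz. We first prove that neither can work. The attractors on which they are based do not occur in any Anosov flow, whatever the gluing map and the remaining pieces.

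We then use a different surgery to construct non-transitive Anosov flows in every odd dimension at least seven. They are torus bundles over a single 3-dimensional flow, and they realize every possible fiber dimension.

\medskip\noindent\textbf{Keywords:} Anosov flow, DA attractor, hyperbolic plug, fiberwise Anosov flow, surgery.
\end{abstract}

\section{Introduction}

In dimension three, non-transitive Anosov flows are plentiful. Franks and Williams~\cite{FW} found the first one. They deformed a suspension into a derived-from-Anosov (DA) flow, removed a neighborhood of the repelling orbit, and glued what remained to a time-reversed copy of itself. B\'eguin, Bonatti and Yu~\cite{BBY} later turned this into a general method.

In higher dimensions the literature rests on two constructions of the same kind. Franks and Williams proposed to multiply their DA map by a toral automorphism, aiming at arbitrary stable and unstable dimensions $s,u\ge2$. Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz showed that this fails for fiberwise affine gluing maps. They left open whether some other gluing succeeds \cite[Remark 2.12]{BBGRH}, and Paulet and Zhang~\cite{PZ} recently raised the question again. As a replacement, \cite[Theorem 1.6]{BBGRH} deforms the geodesic flow of a hyperbolic manifold along a totally geodesic hypersurface and doubles the result. These doubles are the accepted examples of non-transitive Anosov flows in higher dimensions; see for instance the introduction of~\cite{PZ}.

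We show that these doubles are not Anosov and that neither construction can be repaired. By a \emph{DA plug} we mean the attracting half of either construction (Definition~\ref{def_plug}).

\begin{theo}\label{thm_nogo}
A DA plug of dimension at least four does not embed in any Anosov flow.
\end{theo}

\begin{coro}\label{cor_nogo}
In dimension at least five, the flows constructed for \cite[Theorem 1.1b]{FW} and for \cite[Theorem 1.6]{BBGRH} are not Anosov, for any choice of gluing diffeomorphism. This remains true if the repelling half is replaced by an arbitrary flow.
\end{coro}

The last remark of~\cite{BBGRH} asks whether a DA surgery on a suspension could produce Anosov flows with $s\ne u$. For DA plugs of toral suspensions, Theorem~\ref{thm_nogo} says that it cannot.

Corollary~\ref{cor_nogo} reopens the question of existence, which we address in the second part of the paper.

\begin{theo}\label{thm_exist}
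There is a non-transitive Anosov flow on a closed $3$-manifold which, for every even $d\ge4$, is the base of a fiberwise affine Anosov flow with fiber $\T^d$.
\end{theo}

\begin{coro}\label{cor_exist}
For every $n\ge3$ there is a smooth non-transitive Anosov flow with $s=u=n$ on a closed manifold of dimension $2n+1$.
\end{coro}

Theorem~\ref{thm_exist} answers \cite[Question 2.9]{BBGRH}. By \cite[Theorems 1.2 and 1.3]{BBGRH}, no other $d\ge1$ can occur over a non-transitive 3-dimensional flow. The statement of \cite[Theorem 1.6]{BBGRH} is thus recovered, with different examples, for all $n\neq2$.

\begin{rema}
Our flows are obtained by pulling back flat torus bundles from a surface. Such bundles were introduced by Tomter~\cite{T} over geodesic flows. Zhang~\cite{Z} has used similar bundles over the codimension one flows of Fenley, Mann and Potrie~\cite{FMP}, which are transitive and have $s\ne u$. Tomter's representations have dimension divisible by four. To reach the other fiber dimensions we construct a suitable surface group in $SL(6,\Z)$.
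\end{rema}

We do not settle the following two cases. The second was singled out after \cite[Question 1.10]{BBGRH}.

\begin{question}
Is there a non-transitive Anosov flow in dimension five? Is there one with $s\ne u$?
\end{question}

Section~\ref{sec_nogo} locates the error in the published gluing and proves Theorem~\ref{thm_nogo}. Section~\ref{sec_exist}, which is independent of it, proves Theorem~\ref{thm_exist}. Statements of~\cite{BBGRH} are numbered as in the arXiv version.

\section{DA plugs and unstable holonomy}\label{sec_nogo}

\subsection{Definition of DA plugs}

We consider two families of algebraic Anosov flows. Each comes with an invariant submanifold $K$ and a closed tubular neighborhood $V$ of $K$.

\smallskip
\noindent\textbf{(T)} The flow is the suspension of a hyperbolic automorphism $A$ of a torus. The submanifold $K$ is the suspension of an invariant subtorus $T_0$, and the automorphism induced on the quotient by $T_0$ has one-dimensional stable space. The set $V$ is the preimage of a small tubular neighborhood of the zero orbit in the suspension of this quotient.

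\smallskip
\noindent\textbf{(H)} The flow is the geodesic flow of a closed hyperbolic $(m+1)$-manifold, and $K=SN$ is the unit tangent bundle of a connected, two-sided, closed embedded totally geodesic hypersurface $N$.

To describe $V$ in case (H), use the hyperboloid model in $\R^{m,1}\oplus\R e$, with $\wt N=\bH^m\subset\R^{m,1}$. For a unit vector $v$ based at $P$ put
\[
\xi^\pm=P\pm v,\qquad \eta^\pm=\langle\xi^\pm,e\rangle,\qquad \eta=(\eta^+,\eta^-).
\]
The geodesic flow multiplies the null vectors $\xi^\pm$ by $e^{\pm t}$, and its weak stable leaves are the level sets of the ray $[\xi^+]$. We take $V=\{\eta\in\Delta\}$, where $\Delta\subset\R^2$ is a small smooth convex disc around the origin. The small level sets of $\eta$ are orbits of $\mathrm{Isom}(\bH^m)$, so the Sasaki tubes used in~\cite{BBGRH} have this form.

\begin{defi}\label{def_plug}
A \emph{DA plug} is the complement $W$ of the interior of $V$, equipped with a vector field such that:
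\begin{enumerate}
\item the field points into $W$ along $\Sigma=\partial V$;
\item its maximal invariant set is a hyperbolic attractor, whose weak stable foliation on $W$ is the restriction of the weak stable foliation of the algebraic flow.
\end{enumerate}
We write $\cG$ for the trace of this foliation on $\Sigma$. The plug \emph{embeds in an Anosov flow} $\varphi^t\colon M\to M$, with $M$ closed and connected, if there is a codimension zero $C^1$ embedding $W\to M$ taking oriented orbits into oriented orbits.
\end{defi}

The attracting half of the Franks--Williams construction is of type (T). That of~\cite{BBGRH} is of type (H), by \cite[Proposition 3.8]{BBGRH}.

\begin{rema}[The flip gluing]
In~\cite{BBGRH} two copies of $W$ are glued by $v\mapsto-v$. This map takes $\cG$ to the trace on $\Sigma$ of the weak unstable foliation of the geodesic flow, and the two traces are asserted to be transverse. However, both traces contain the geodesic direction wherever that direction is tangent to $\Sigma$. Only the DA flow is transverse to $\Sigma$. The geodesic flow induces the field $(\eta^+,-\eta^-)$, which leaves $\Delta$ along one axis and enters it along the other, so tangencies exist. The sketch of \cite[Proposition 3.10]{BBGRH} relies on the same transversality claim.
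\end{rema}

We prove a stronger statement than Theorem~\ref{thm_nogo}, which involves only the boundary of the plug.

\begin{theo}\label{thm_boundary}
Let $(\Sigma,\cG)$ be the boundary of a DA plug, of type {\rm(T)} with $\dim T_0>0$ or of type {\rm(H)} with $m\ge2$. Then $\Sigma$ has no $C^1$ embedding as a hypersurface transverse to an Anosov flow for which $\cG$ is complementary to the trace of the weak unstable foliation.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thm_nogo}, assuming Theorem~\ref{thm_boundary}]
Suppose that $W$ embeds in $\varphi^t$. Weak stable leaves are determined by forward orbits, so $\cG$ is the trace of the weak stable foliation of $\varphi^t$. It is therefore complementary to the unstable trace, and Theorem~\ref{thm_boundary} leaves only type (T) with $T_0$ a point. In that case $\varphi^t$ is non-transitive and $s=1$. But codimension one Anosov flows in dimension at least four are transitive~\cite{V}.
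\end{proof}

Both cases of Theorem~\ref{thm_boundary} are proved in the same way. We lift a path along the unstable foliation, starting from many different points. The lifts that go far backward in time start in a very small set. The other lifts have almost no hyperbolicity, and they cannot account for the exponential complexity of $\cG$.

\subsection{Holonomy of the unstable foliation}

Let $\Sigma$ be a closed $C^1$ hypersurface transverse to an Anosov flow $\varphi^t$. Let $\cF$ be the trace of the weak unstable foliation, and let $\cG$ be a complementary $C^1$ foliation, with leafwise distance $d_\cG$. A \emph{$u$-path} is a path in a leaf of $\cF$.

A weak unstable leaf is covered by $W^{uu}(y_0)\times\R$ through the map $(y,t)\mapsto\varphi^ty$. The \emph{height} $\tau_c(r)$ of a $u$-path $c$ is the increment of the coordinate $t$ along $c|_{[0,r]}$.

In the rest of this section, $C$ denotes constants that may change from line to line but never depend on $n$, $H$ or $\eps$.

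\begin{lemm}\label{lem_hol}
Given $L,\delta>0$, there are $C,a>0$ with the following property. Let $n\ge2$, $H\ge0$ and $R=ne^H$. Let $c\colon[0,n]\to\Sigma$ be a $u$-path of speed at most $L$ with $\tau_c\ge-H$.
\begin{enumerate}
\item Every $q$ with $d_\cG(q,c(0))\le R^{-C}$ is the initial point of a $u$-path $c'$ such that $c'(r)$ lies in the $\cG$-plaque of $c(r)$ and
\[
d_\cG(c'(r),c(r))\le e^{-a(\tau_c(r)+H)},\qquad|\tau_{c'}(r)-\tau_c(r)|\le1 .
\]
\item If $c$ is a loop with $\tau_c(n)=0$, then so is each $c'$.
\item Consider more than $R^C$ such paths $c$, all with the same initial point and with $\tau_c(n)\le H$. Then the endpoints of two of them can be joined by a $u$-path of length at most $\delta$, so as to form a loop of total height zero.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $0<a\le b$ such that, for $t\ge0$, the norms of $D\varphi^t|_{E^{ss}}$ and $D\varphi^{-t}|_{E^{uu}}$ are at most $Ce^{-at}$, and $\|D\varphi^{\pm t}\|\le Ce^{bt}$. Fix $\rho_0>0$ much smaller than the scale of local product structure. For a large constant $C_0$ put
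\[
T=H+a^{-1}\log(C_0n),\qquad \hat c(r)=\varphi^{-T-\tau_c(r)}(c(r)).
\]
The path $\hat c$ is tangent to $E^{uu}$. Its length is at most $CLne^{-a(T-H)}\le\rho_0$.

Let $y\in W^{ss}_{\rho_0}(\hat c(0))$. Let $y(r)$ be the point where the local weak unstable manifold of $y$ meets $W^{ss}_{loc}(\hat c(r))$. The path $\varphi^{T+\tau_c(r)}y(r)$ lies in a weak unstable leaf and stays within $Ce^{-a(T+\tau_c(r))}$ of $c(r)$. Slide each of its points, inside its local weak unstable manifold, to the $\cG$-plaque of $c(r)$. By uniform transversality this changes the distance to $c(r)$ by a bounded factor. If $C_0$ is large, the resulting path $c'$ satisfies both estimates in (1). The set $\varphi^TW^{ss}_{\rho_0}(\hat c(0))$ contains a strong stable ball of radius $\rho_0e^{-bT}/C$, so the points $c'(0)$ fill a $\cG$-ball of radius $R^{-C}$. This proves (1).

In case (2) the path $\hat c$ is closed, hence so is $y(\cdot)$, and the claim follows.

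For (3), the path $c$ lifts to $r\mapsto(\hat c(r),\tau_c(r))$ under the map $(y,t)\mapsto\varphi^{T+t}y$. The lift ends in $W^{uu}_{\rho_0}(\varphi^{-T}c(0))\times[-H,H]$, where this map is $R^C$-Lipschitz. Divide this set into at most $R^C$ cells with images of diameter much smaller than $\delta$. Two of the lifts end in the same cell. The endpoints of the corresponding paths lie in one plaque of $\cF$. The loop formed by joining them has a closed lift, so its total height is zero.
\end{proof}

In both applications we work in a covering of $\Sigma$, or in an open part of one. There we have a submersion whose fibers are unions of leaves of $\cG$. It restricts to a local diffeomorphism on each leaf of $\cF$. A \emph{lift} of a path $x$ in the target is a $u$-path projecting to $x$. A lift is determined by any one of its points and depends continuously on it. If $c$ is a lift of $x$, then so are the paths $c'$ of Lemma~\ref{lem_hol}.

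\begin{lemm}\label{lem_thin}
Consider a family of lifts of one path $x|_{[0,n]}$, all of speed at most $L$. Suppose that for each integer $j$ the points $c(j)$ lie in a union of $k$ unit balls of $d_\cG$. Then the initial points of those lifts with $\min\tau_c<-\eps n$ are covered by $kn^C$ balls of radius $Ce^{-a\eps n}$.
\end{lemm}

\begin{proof}
For such a lift $c$, choose an integer $j$ at which $\tau_c$ is smallest among integers. The reverse of $c|_{[0,j]}$ has height at least $-C$ throughout, and final height at least $\eps n-C$. By Lemma~\ref{lem_hol}(1), any lift $c'$ with $d_\cG(c'(j),c(j))\le n^{-C}$ satisfies $d_\cG(c'(0),c(0))\le Ce^{-a\eps n}$. It remains to cover the $k$ balls, for each $j$, by polynomially many sets of diameter $n^{-C}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_boundary} for suspensions}

Suppose that such an embedding exists. Let $E=E^s\oplus E^u$ be the universal cover of the torus, and let $E_0$ be the subspace corresponding to $T_0$. A bar denotes projection to $E/E_0$. The space $E_0^s=E_0\cap E^s$ is non-zero, because $A|_{T_0}$ is a hyperbolic automorphism.

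The suspension is covered by $E\times\R$, with metric $|dz|_t^2+dt^2$, where $|v|_{t+1}=|Av|_t$. As $t$ increases, these norms decrease on $E^s$ and increase on $E^u$, at exponential rate at least some $\lambda>0$. Let $\wt\Sigma$ be the lift of $\Sigma$ that surrounds $E_0\times\R$. It is invariant under translation by $E_0$, and $|\bar z|_t$ is bounded on it. Our submersion is $(z,t)\mapsto z^u$. By compactness of $\Sigma$, the norm of a vector tangent to $\cF$ is at most $C|dz^u|_t$.

\smallskip
\noindent\emph{The lifts of a ray.} Choose $q_0\in\wt\Sigma$ with $\bar z^u\neq0$. Choose a piecewise $C^1$ path $x\colon[0,\infty)\to E^u\setminus E_0$ which starts at $z^u(q_0)$ and satisfies $x(r+2)=A^2x(r)$. Then $|x'(r)|_{-r}\le C$ and $|\bar x(r)|_{-r}\ge1/C$.

Write a lift of $x$ as $(x(r)+y(r),t(r))$ with $y(r)\in E^s$, and put $\theta(r)=t(r)+r$. Since $|\bar x(r)|_{t(r)}\le C$, the function $\theta$ is bounded above. Hence the speed of the lift is at most $Ce^{\lambda\theta}\le C$, and the lift exists for all $r\ge0$. Moreover $\theta'\ge1-Ce^{\lambda\theta}$. So $|\theta|\le C$ for all lifts whose initial value $t(0)$ lies in a fixed compact set.

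For these lifts $|y'(r)|_{-r}\le C$. Thus $y(r)$ converges to a limit $\omega$, which is a continuous function of the initial point, and
\begin{equation}\label{eq_shadow}
|y(r)-\omega|_{-r}\le C .
\end{equation}
Since $|\bar y(r)|_{-r}\le C$, we have $\omega\in E_0^s$.

\smallskip
\noindent\emph{The level sets of $\omega$ are large.} The leaf of $\cG$ through $q_0$ is $E_0^s$-invariant and has dimension $\dim E_0^s+1$. Take a short arc $\sigma\colon[0,1]\to\wt\Sigma$ in this leaf, transverse to the $E_0^s$-orbits. By~\eqref{eq_shadow}, $|\omega(\sigma(\ell)+v)-v|_0$ is bounded independently of $\ell$ and of $v\in E_0^s$.

Let $B\subset E_0^s$ be a large ball and put $Q=\sigma([0,1])+B$. By Brouwer's theorem, for every $w$ in the unit ball of $E_0^s$, the set $Q_w=Q\cap\omega^{-1}(w)$ meets every disc $\sigma(\ell)+B$.

\smallskip
\noindent\emph{Counting.} Fix $\eps>0$. By~\eqref{eq_shadow}, at each time $j$ the lifts starting in $Q_w$ lie in a subset of bounded diameter of the fiber $z^u=x(j)$. So Lemma~\ref{lem_thin} applies with $k$ bounded. For large $n$, the balls it provides cannot cover $Q_w$, because the Lipschitz function $\ell$ maps $Q_w$ onto $[0,1]$. Hence each $Q_w$ contains a point $q_w$ whose lift satisfies $\tau\ge-\eps n$ on $[0,n]$.

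Let $\rho=(ne^{\eps n})^{-C}$ be the radius in Lemma~\ref{lem_hol}(1). If $d_\cG(q_w,q_{w'})\le\rho$, the two lifts are within distance $1$ at time $n$. Then~\eqref{eq_shadow} gives $|w-w'|_{-n}\le C$, and so $|w-w'|_0\le Ce^{-\lambda n}$. The unit ball of $E_0^s$ is therefore covered by $C\rho^{-\dim Q}$ sets of diameter $Ce^{-\lambda n}$. For $\eps$ small and $n$ large this is impossible. \qed

\subsection{Proof of Theorem~\ref{thm_boundary} for geodesic flows}

Again suppose that such an embedding exists. Let $\wt\Sigma=\{\eta\in\partial\Delta\}\subset S\bH^{m+1}$, so that $\Sigma=\wt\Sigma/\pi_1(N)$. Let $\wt\Sigma_+$ be the part where $\eta^+>0$, and let $\Xi$ be the corresponding open arc of $\partial\Delta$.

\smallskip
\noindent\emph{Coordinates.} On $\wt\Sigma_+$ write $\xi^+=\eta^+(x+e)$ with $x\in\bH^m$. The map $x$ is our submersion. Let $p\in\bH^m$ be the orthogonal projection of the foot point $P$, and put $d=\dist(x,p)$. With $h=(\eta^++\eta^-)/2$, the identity $\langle P,\xi^+\rangle=-1$ reads
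\[
\cosh d=\frac{1/\eta^++h}{\sqrt{1+h^2}} .
\]
Thus $d$ depends only on $\eta$, and $e^{-d}$ is comparable to $\eta^+$. The direction $w$ of $p$ as seen from $x$, together with $\eta$, identifies each fiber of $x$ with the annulus $S^{m-1}\times\Xi$. The function $d$ tends to infinity at both ends of this annulus.

The seminorm $\langle d\xi^+,d\xi^+\rangle^{1/2}$ is continuous and invariant on all of $\wt\Sigma$, and its kernel is $T\cG$. On $\wt\Sigma_+$ it equals $\eta^+|dx|$. By compactness of $\Sigma$, every lift of a path $x(r)$ satisfies
\begin{equation}\label{eq_speed}
\text{speed}\le Ce^{-d}|x'(r)| .
\end{equation}
In particular $|(\eta^+)'|\le C\eta^+|x'|$, so lifts never leave $\wt\Sigma_+$. Hence $\cF$ makes $\wt\Sigma_+/\pi_1(N)\to N$ a flat bundle.

\smallskip
\noindent\emph{Lifts of geodesics.} Fix $\eta_0\in\Xi$, and let $d_0$ be the corresponding value of $d$. We claim that there is $D_0>d_0+1$ such that, for every lift of a unit speed geodesic,
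\begin{equation}\label{eq_rest}
\text{$p$ moves by at most $1$ during any time interval on which $d\ge D_0$.}
\end{equation}
Let $p_1$ be the position of $p$ at the start of the interval, and let $x(r_*)$ be the point of the geodesic closest to $p_1$. As long as $p$ is within $1$ of $p_1$, the bound~\eqref{eq_speed} gives
\[
|p'|\le C\min(e^{-D_0},e^{-|r-r_*|}).
\]
The integral of the right side is less than $1$ when $D_0$ is large, which proves the claim.

Distance to a point is convex along geodesics. So~\eqref{eq_rest} implies
\begin{equation}\label{eq_convex}
d(r)\le\max\big(D_0,d(0),d(n)\big)+2\qquad(0\le r\le n).
\end{equation}

Fix $o\in\bH^m$. Choose a compact arc $I\subset\Xi$ containing $\eta_0$, with $d\ge D_0+2$ at both endpoints. Let $Q=S^{m-1}\times I$ in the fiber over $o$, and put $D_1=\max_Qd+2$. For a unit vector $\zeta$ at $o$, let $x_\zeta$ be the geodesic ray it generates.

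\begin{lemm}\label{lem_neutral}
There is $C_1\ge1$ with the following property. For every $\eps>0$, all large $n$ and every $\zeta$, some lift of $x_\zeta|_{[0,n]}$ starting in $Q$ satisfies
\[
d\le D_1,\qquad\tau\ge-\eps n,\qquad\tau(n)\le C_1\eps n .
\]
\end{lemm}

\begin{proof}
Apply Lemma~\ref{lem_thin} to the lifts that start in $Q$ and satisfy $d\le D_1$ on $[0,n]$. Since $m\ge2$, for large $n$ there is $w$ in the hemisphere opposite to $\zeta$ such that the arc $\{w\}\times I$ avoids all the resulting balls.

The ray $x_\zeta$ moves away from the points $p$ associated with this arc. By~\eqref{eq_rest}, the lifts starting at the two endpoints of the arc keep $d>D_0$. They therefore stay on opposite sides of $\{\eta=\eta_0\}$. It follows that the arc contains a subarc $J$ whose image at time $n$ lies in $\{d\le D_0\}$ and joins $\{d=d_0\}$ to $\{d=D_0\}$. This image has diameter at least $1/C$.

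By~\eqref{eq_convex}, all lifts starting in $J$ satisfy $d\le D_1$. By the choice of $w$, they also satisfy $\tau\ge-\eps n$. Cover $J$ by $C/\rho$ balls centered on $J$, of radius $\rho=(ne^{\eps n})^{-C}$. By Lemma~\ref{lem_hol}(1), the image of each ball has diameter at most $2e^{-a\tau(n)}$, where $\tau$ is the height of the lift of its center. So $e^{-a\tau(n)}\ge\rho/C$ for one of the centers. This gives the last inequality.
\end{proof}

\noindent\emph{A loop of height zero.} Choose $e^{(m-1)n}/C$ directions $\zeta$ for which the points $x_\zeta(n)$ are pairwise more than $1$ apart. For at least a fraction $\rho^m/C$ of them, the initial points given by Lemma~\ref{lem_neutral} lie within $\rho$ of a single point $q$. By Lemma~\ref{lem_hol}(1), the lifts of these rays starting at $q$ satisfy the bounds of Lemma~\ref{lem_neutral} up to an additive constant.

If $\eps$ is small and $n$ is large, there are enough of these lifts to apply Lemma~\ref{lem_hol}(3) to their images in $\Sigma$, with $H=C_1\eps n+1$. We fix $\delta$ beforehand, so small that the connecting $u$-path stays in $\{\eta^+>0\}$ and projects to a path of length at most $1$ in $N$. We obtain a closed $u$-path of total height zero. Its projection $\gamma$ to $N$ is not contractible, because the points $x_\zeta(n)$ are more than $1$ apart.

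Consider the points of the fiber over $o$ from which $\gamma$ lifts to a loop of total height zero. This set is non-empty and closed, and it is open by Lemma~\ref{lem_hol}(2). The annulus is connected. So the class $g\ne1$ of $\gamma$ in $\pi_1(N)$ has trivial holonomy in the flat bundle.

This means that the geodesic segment from $o$ to $go$ lifts to a path from $q'$ to $gq'$, for every $q'$ over $o$. By~\eqref{eq_rest}, $\dist(p,gp)\le1$ for all $p\in\bH^m$ far enough from $o$. But $g$ is a loxodromic isometry and $m\ge2$, so its displacement is unbounded. This contradiction completes the proof. \qed

\section{Proof of Theorem~\ref{thm_exist}}\label{sec_exist}

We construct a non-transitive Anosov 3-flow together with a map to a hyperbolic surface which sends orbits to uniform quasi-geodesics. Flat torus bundles over the surface then pull back to fiberwise Anosov flows.

\subsection{Surface groups in $SL(d,\Z)$}

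We call a representation of a closed surface group into $SL(d,\Z)$ \emph{totally Fuchsian} if, over $\R$, it is a direct sum of representations into $SL(2,\R)$, each discrete and faithful in $PSL(2,\R)$.

\begin{prop}\label{prop_rep}
There is a closed oriented hyperbolic surface whose fundamental group $\Gamma$ has a totally Fuchsian representation into $SL(d,\Z)$ for every even $d\ge4$.
\end{prop}

\begin{proof}
Any two closed hyperbolic surface groups have isomorphic finite index subgroups, and we may take direct sums. So it suffices to treat $d=4$ and $d=6$ separately.

For $d=4$ we use Tomter's example~\cite{T}. Take an order in a quaternion division algebra over $\Q$ that splits over $\R$. A torsion-free finite index subgroup of its units of norm one acts on the order by left multiplication, and this action is totally Fuchsian.

For $d=6$, let $k=\Q(w)$, where
\[
w^3-21w^2+12w-1=0 .
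\]
The polynomial changes sign in each of $(0,\frac15)$, $(\frac15,1)$ and $(1,21)$, and it is irreducible modulo $2$. So $k$ is a totally real cubic field, $w$ is a totally positive unit, and $2$ is inert in $k$. Consider the algebraic integers
\[
x=5-w^{-1},\qquad z=w+2 .
\]
The equation for $w$ is equivalent to $x^2=w+4+2w^{-1}$. Hence $|x|>2$ and $z>2$ at every real place. Choose $A,B\in SL(2,\mathbb C)$ with $\tr A=\tr B=x$ and $\tr AB=z$. Then
\[
\tr[A,B]=2x^2+z^2-x^2z-2=-wx^2+w^2+4w+2=0 .
\]

The elements $1,A,B,AB$ span a quaternion algebra over $k$. Over the integers of $k$ they span an order of reduced discriminant $\tr[A,B]-2=-2$; see~\cite{MR} for the standard facts on quaternion algebras used here. So the algebra is unramified at all odd primes. It splits at every real place, since $x^2>4$ there. Only the single prime above $2$ could ramify, and the number of ramified places is even. Hence the algebra is $M_2(k)$. The order preserves a lattice in $k^2\cong\Q^6$, which embeds $\langle A,B\rangle$ in $SL(6,\Z)$. Over $\R$ this representation is the sum of the three Galois conjugates.

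We now use the following fact \cite[\S3]{Gol}. A pair $A,B\in SL(2,\R)$ with $\tr A,\tr B,\tr AB>2$ and $\tr[A,B]=-2\cos(\vartheta/2)$, where $0<\vartheta<2\pi$, generates the holonomy of a hyperbolic torus with one cone point of angle $\vartheta$. It applies to each Galois conjugate, after changing the signs of both $A$ and $B$ if necessary, and gives $\vartheta=\pi$. So each conjugate induces a discrete, faithful and cocompact representation of the orbifold group $\langle A,B\mid[A,B]^2\rangle$ in $PSL(2,\R)$. Any torsion-free finite index subgroup of $\langle A,B\rangle\subset SL(6,\Z)$ is then a totally Fuchsian surface group.
\end{proof}

\subsection{The surgery}

We insert into two copies of a geodesic flow a block of the form $S^1\times P$, where $P$ is a surface. Blocks whose periodic orbits are circle fibers go back to Bonatti and Langevin~\cite{BL} and were developed by Barbot and Fenley~\cite{BF}. Twisting along a transverse annulus is the idea behind the surgeries of Handel and Thurston~\cite{HT} and Goodman~\cite{Goo}.

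\smallskip
\noindent\emph{The surface $P$.} Fix a small $\kappa>0$ and let $S=[-\kappa,\kappa]^2$, with coordinates $(\ell,t)$ and vector field $\partial_t$. In the interior of each of the left and right halves of $S$, create a saddle--source pair (a Cherry cell). Remove a small open disc around each source, and call the result $P^+$. Each saddle has one stable separatrix coming from the bottom side and one coming from the circle around its source. Both unstable separatrices reach the top side. The saddles are the only recurrent points. We take them to be linear, of the form $p\,\partial_p-q\,\partial_q$.

Let $P^-$ be obtained from $P^+$ by reflecting in $t$ and reversing the vector field. It has two exit circles, and its field again equals $\partial_t$ near $\partial S$.

Glue the left circle of $P^-$ to the right circle of $P^+$, and the right circle of $P^-$ to the left circle of $P^+$, without matching any separatrices. We get a surface $P$ with two square boundary components. Its vector field $Y$ has four saddles and no saddle connections.

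Let $h\colon P\to\R$ be a smooth function which vanishes near $\partial P$, equals $+1$ near the two left saddles, and equals $-1$ near the two right saddles. The stable separatrices meet the two bottom sides in finitely many points, which we call \emph{cuts}. Give each cut the sign of $h$ at its saddle. From left to right the signs are
\begin{equation}\label{eq_signs}
+,-\quad\text{on }P^+,\qquad\qquad+,-,+,-,+,-\quad\text{on }P^- .
\end{equation}
Indeed, each cell of $P^-$ contributes its own two stable separatrices and, between them, one separatrix of the opposite saddle of $P^+$.

\smallskip
\noindent\emph{The twist.} On $S^1\times P$ consider the field $Y+h\,\partial_\theta$. Away from the cuts, its transition map from the bottom faces to the top faces has the form
\[
(\theta,\ell)\mapsto(\theta+\psi(\ell),f(\ell)).
\]
The saddles are linear with eigenvalues $\pm1$. Therefore $|f'|$ is bounded above and away from zero. On each side of a cut $\ell_0$ of sign $\pm$, the transition time is $-\log|\ell-\ell_0|$ and $\psi$ is $\mp\log|\ell-\ell_0|$, in both cases up to a function that is smooth up to $\ell_0$. Near the ends of a bottom side, $f$ is the identity and $\psi=0$.

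By changing $h$ in a flow box, we can add to $\psi$ any smooth function with compact support in the interior of one of the intervals determined by the cuts. By~\eqref{eq_signs}, $\psi$ goes from $0$ to $+\infty$ on each leftmost interval and from $-\infty$ to $0$ on each rightmost interval. On every other interval it goes from one infinity to the opposite one. We may therefore arrange that
\begin{equation}\label{eq_twist}
\begin{cases}
\psi'\ge0&\text{on the outer intervals (where also $f'>0$),}\\
|\psi'|\ge4(2+\sup|f'|)&\text{on the inner intervals.}
\end{cases}
\end{equation}
The data $P,Y,h$ are now fixed. They do not depend on the length of the circle $S^1$.

\smallskip
\noindent\emph{The flow.} Let $F$ be a surface with the fundamental group $\Gamma$ of Proposition~\ref{prop_rep}. Choose a hyperbolic metric on $F$ with a very short simple closed geodesic $\gamma$, and parametrize $\gamma$ by arclength $\theta\in S^1$. Let $\nu(\theta,\ell)$ be the unit vector at $\gamma(\theta)$ which makes angle $\ell$ with a fixed normal, with positive $\ell$ tilting toward $\gamma'$. If $g^t$ is the geodesic flow, then
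\[
(\theta,\ell,t)\mapsto g^t\nu(\theta,\ell)
\]
embeds $S^1\times S$ in the unit tangent bundle $SF$, and it takes $\partial_t$ to the geodesic field.

Remove the interior of this set from each of two copies of $SF$, and glue in the block $S^1\times P$. We obtain a smooth non-singular flow $\varphi^t$ on a closed connected 3-manifold $M$. The two tori lying over the glued circles are transverse to the flow. Together they separate $M$, and orbits cross them only from the side of $P^-$ to the side of $P^+$. Hence $\varphi^t$ is not transitive.

A \emph{passage} is a maximal orbit segment in the block. Consecutive passages are separated by geodesic arcs of length at least $T_0$. By the collar lemma, we can make $T_0$ as large as we like by shortening $\gamma$.

\subsection{Growth along orbits}

Put $D_t=\mathrm{diag}(e^t,e^{-t})$.

\begin{lemm}\label{lem_prod}
Let $0<c\le1$. Let $B_0,\dots,B_k$ be real $2\times2$ matrices with $|(B_i)_{11}|\ge c\|B_i\|>0$, and suppose that $e^{2T_i}\ge6/c^2$ for $1\le i\le k$. Then
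\[
\big|(B_kD_{T_k}B_{k-1}\cdots D_{T_1}B_0)_{11}\big|\ge2^{-k}e^{T_1+\dots+T_k}\prod_i|(B_i)_{11}| .
\]
\end{lemm}

\begin{proof}
Suppose $|v_2|\le\frac c2|v_1|$. Then $|(B_iv)_1|\ge\frac12|(B_i)_{11}||v_1|$ and $|(B_iv)_2|\le\frac3c|(B_iv)_1|$. The next diagonal matrix returns $B_iv$ to the original cone. Start with $v=(1,0)$ and iterate.
\end{proof}

We also use a criterion of Yoccoz, in the form given by Bochi and Gourmelon \cite[Theorem A]{BG}. Consider a continuous invertible linear cocycle on a plane bundle over a compact space, with singular values $\sigma_1\ge\sigma_2$. If $\sigma_2/\sigma_1$ decays uniformly exponentially along orbits, then the cocycle has a dominated splitting into two lines. The growth along these lines is then comparable to $\sigma_1$ and $\sigma_2$.

In the next two proofs, the constants $c>0$ are independent of $T_0$. Choose small linearizing boxes around the saddles, and let $U\subset S^1\times P$ be their preimage. We may assume that $h=\pm1$ on $U$, and that every passage meets $U$ in at most one interval. A passage spends a bounded time outside $U$.

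\begin{prop}\label{prop_anosov}
If $T_0$ is large, then $\varphi^t$ is Anosov.
\end{prop}

\begin{proof}
Let $\Psi^t$ be the cocycle induced by $D\varphi^t$ on the quotient of $TM$ by the flow direction. Outside the block we use the frame of Jacobi fields $e^u=(1,1)$, $e^s=(1,-1)$, written in the coordinates $(J,J')$. In this frame a geodesic arc of length $T$ acts by $D_T$. We will show that a passage of duration $T$ contributes a matrix $B$ with
\begin{equation}\label{eq_good}
|B_{11}|\ge c\|B\|,\qquad|B_{11}|\ge ce^T .
\end{equation}

\emph{Complete passages.} Along the annulus $\{t=0\}$ we have $(J,J')=(\cos\ell\,d\theta,d\ell)$. Apart from a factor $D_\kappa$ on each side, a complete passage therefore acts on $(J,J')$ by
\[
\begin{pmatrix}\cos f/\cos\ell&\psi'\cos f\\0&f'\end{pmatrix}.
\]
In the frame $(e^u,e^s)$, the upper left entry of this map is
\[
\tfrac12\big(\cos f/\cos\ell+\psi'\cos f+f'\big).
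\]
By~\eqref{eq_twist}, its absolute value is at least $c(1+|\psi'|)$. The norm of the matrix and $e^T$ are both comparable to $1+|\psi'|$. This proves~\eqref{eq_good}.

\emph{The two ends of an orbit segment.} Fix a large $t_0$. Shorten the segment by a bounded amount, so that each endpoint either lies outside the interior of the block, or lies in a visit to $U$ of which the segment contains at least time $t_0$.

In $U$ the flow is generated by $p\,\partial_p-q\,\partial_q+h\,\partial_\theta$. It multiplies the vector $\partial_p$ by $e^t$. The form $\alpha=dp-hp\,d\theta$ vanishes on the flow direction, and its pull-back by $\varphi^t$ is $e^t\alpha$. In particular, a segment of duration $t$ contained in $U$ satisfies $\|\Psi^t\|\ge ce^t$.

If the segment starts in $U$, we follow the vector $\partial_p$. The orbit leaves $U$ close to $\{q=0\}$, where $\partial_p$ is a non-zero multiple of $\partial_\theta$ modulo the flow direction. The field $\partial_\theta$ is invariant in the block and has non-zero $e^u$-component on the top faces. So for large $t_0$ the image of $\partial_p$ at the top face is a column vector satisfying~\eqref{eq_good}.

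If the segment ends in $U$, we pull back $\alpha$. The orbit enters $U$ close to $\{p=0\}$, where $\alpha=dp$. This form pulls back to a non-zero multiple of $d\ell$ on the bottom face, and $d\ell(e^u)\ne0$. So we get a row vector satisfying~\eqref{eq_good}. We complete such a column or row to a $2\times2$ matrix by zeros.

\emph{Conclusion.} A segment of duration $t$ meets at most $t/T_0+2$ passages. Initial and final geodesic arcs simply multiply the upper left entry by the exponential of their length. For large $T_0$, Lemma~\ref{lem_prod} gives $\|\Psi^t\|\ge e^{3t/4}/C$.

Geodesic arcs have determinant one. Each passage, complete or not, has bounded determinant, since the flow preserves volume in $U$. Hence $|\det\Psi^t|\le Ce^{t/4}$ for large $T_0$. It follows that $\sigma_1\ge e^{3t/4}/C$ and $\sigma_2\le Ce^{-t/2}$. By the criterion above, $\Psi^t$ is uniformly hyperbolic. For a non-singular flow on a closed manifold this is equivalent to the Anosov property \cite[Proposition 1.1]{D}.
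\end{proof}

The square $S$ is contractible. So there is a continuous map $\pi\colon P\to S$ that restricts to the identity on both boundary squares. Define $j\colon M\to SF$ to be $\mathrm{id}\times\pi$ on the block, and the natural inclusion on the remainder of each copy of $SF$.

\begin{prop}\label{prop_qg}
Suppose that $T_0$ is large. Take an orbit segment of duration $t$, map it to $F$ through $j$, and lift it to $\bH^2$. Then its endpoints are at distance at least $t/2-C$.
\end{prop}

\begin{proof}
Identify $S\bH^2$ with $PSL(2,\R)$, so that the geodesic flow is right multiplication by $D_{t/2}$. Each lift of $S^1\times S$ is parametrized by $g_0\,b_\theta\,k(\ell,t)$, where $k(\ell,t)$ is $O(\kappa)$-close to the identity and
\[
b_\theta=\begin{pmatrix}\cosh(\theta/2)&\sinh(\theta/2)\\\sinh(\theta/2)&\cosh(\theta/2)\end{pmatrix}.
\]
Consider a passage, or part of one, of duration $T$. Let $\Theta$ be the change of $\theta$ along it. Then $|\Theta|\ge T-1/c$, because $h=\pm1$ on $U$. Its image under $j$ has increment $B=k^{-1}b_\Theta k'$, with $k$ and $k'$ close to the identity. Since $\kappa$ is small, $|B_{11}|\ge\|B\|/4$ and $|B_{11}|\ge ce^{T/2}$.

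By Lemma~\ref{lem_prod}, the increment along the whole segment has norm at least $e^{t/4}/C$ when $T_0$ is large. The distance between the endpoints in $\bH^2$ is twice the logarithm of this norm.
\end{proof}

\subsection{Anosov flows on the torus bundles}

\begin{proof}[Proof of Theorem~\ref{thm_exist} and Corollary~\ref{cor_exist}]
Fix $T_0$ large enough for Propositions~\ref{prop_anosov} and~\ref{prop_qg}. Given an even $d\ge4$, let $\varrho\colon\Gamma\to SL(d,\Z)$ be totally Fuchsian. Compose it with the homomorphism $\pi_1(M)\to\Gamma$ induced by $j$, and form the flat bundle
\[
E=(\wt M\times\T^d)/\pi_1(M).
\]
Parallel transport along the orbits of $\varphi^t$ defines a smooth fiberwise affine flow $\Phi^t$ on $E$.

The vertical bundle is a sum of $d/2$ flat plane bundles. By Proposition~\ref{prop_qg}, transport for time $t$ is given, up to bounded factors, by an element of $\Gamma$ of word length at least $t/C-C$. Each Fuchsian summand of $\varrho$ is cocompact, hence a quasi-isometric embedding. So on each plane bundle the transport has norm at least $e^{t/C}/C$, and it preserves area. By the criterion of~\cite{BG}, each plane bundle splits into a uniformly contracted line and a uniformly expanded line. Thus $\Phi^t$ is fiberwise Anosov, which proves Theorem~\ref{thm_exist}.

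The horizontal bundle of the flat connection is also $D\Phi^t$-invariant, and on it the derivative is that of $\varphi^t$. Hence $\Phi^t$ is Anosov with $s=u=d/2+1$. It is not transitive, because its factor $\varphi^t$ is not. Taking $d=2n-2$ proves Corollary~\ref{cor_exist}.
\end{proof}

\begin{rema}
The examples of Theorem~\ref{thm_exist} and the plugs of type (T) both have attractors whose boundary is a torus bundle. In a plug of type (T), the stable subspace of the fiber is constant, and this is what gives the uniform speed bound behind~\eqref{eq_shadow}. In our examples it varies with the stable leaf of the base. Our proof of Theorem~\ref{thm_nogo} does not cover DA attractors derived from automorphisms of non-abelian nilmanifolds, where this subspace can also vary. It would be interesting to know whether one of those embeds in an Anosov flow.
\end{rema}

\end{document}
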